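# Refined Vafa–Witten invariants and S-duality for Enriques surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the K-theoretic Vafa–Witten invariants of an Enriques surface in every rank, for every Mukai vector and for both Brauer classes. For the trivial Brauer class this proves Oberdieck's conjecture, and with it the refined Klemm–Mariño formula. We deduce refined S-duality, with all torsion fluxes, in rank two and in every odd rank. The main step identifies a Nekrasov–Okounkov virtual structure sheaf with the graded de Rham complex of the Donaldson–Thomas Hodge module.

## 1. Introduction

Let $Y$ be a complex Enriques surface with canonical bundle $\omega$ and K3 cover $\pi:X\to Y$. Let $\Gamma=\{1,\iota\}$ be the deck group.

### Previous results

Oberdieck [O1] computed the unrefined, untwisted Vafa–Witten invariants of $Y$ using Gromov–Witten theory. In [O2] he conjectured a formula for their K-theoretic refinement, which was defined by Thomas [T1] and Liu [Li]. The formula was known for primitive classes of odd rank and in some cases of small square. The K3 analogue is a theorem of Thomas [T2].

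For the nontrivial Brauer class, van Bree and Wang [vBW] computed the unrefined invariants in rank two. Their motivation was the S-duality conjecture of Vafa and Witten [VW], in the form with torsion fluxes [W]. For K3 surfaces, S-duality in prime rank is due to Jiang and Kool [JK].

### The invariants

Let $\mathcal A$ be either $\mathcal O_Y$ (put $d=1$) or an Azumaya algebra of degree $d=2$ representing the nontrivial Brauer class. As in [vBW], we choose it unobstructed. The Mukai vector $v=\mathrm{ch}(E)\,\mathrm{ch}(\mathcal A)^{-1/2}\sqrt{\mathrm{td}_Y}$ of an $\mathcal A$-module lies in the lattice (see §2)
$$\Lambda=\{(d\rho,\beta,\tfrac m{2d}) : \rho,m\in\mathbb Z,\ \beta\in \mathrm{Num}(Y),\ m\equiv\rho \bmod 2\},\qquad v^2=\beta^2-\rho m .$$
Assume that the rank $r=d\rho$ is positive. A polarization $H$ is *generic* for $v$ if it is orthogonal to no $\xi\in\mathrm{Num}(Y)$ with $-r^2v^2-r^4\le\xi^2<0$.

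Fix $n\gg0$ and put $\chi(v)=\chi(E(n))$. Let $P_v$ be the moduli space of Joyce–Song pairs $(E,\theta,e)$. Here:

- $E$ is a Gieseker semistable $\mathcal A$-module of class $v$;
- $\theta:E\to E\otimes\omega$ is $\mathcal A$-linear;
- $e\in H^0(E(n))$ is nonzero and lies in no proper $\theta$-invariant submodule with the same reduced Hilbert polynomial.

Because $\omega$ is torsion, $E$ is semistable exactly when $(E,\theta)$ is.

The space $P_v$ is open in the $(-1)$-shifted cotangent stack of the stack of pairs $(E,e)$. The torus $T=\mathbb C^*$ scales $\theta$ with character $t$. With $\mathcal V=R\Gamma(E(n))-R\mathrm{Hom}_{\mathcal A}(E,E)$ we have
$$T^{\rm vir}=\mathcal V-t\mathcal V^\vee,\qquad \widehat{\mathcal O}^{\rm vir}=\mathcal O^{\rm vir}\otimes\det\mathcal V^\vee\otimes t^{\operatorname{rk}\mathcal V/2}.$$
Put $\mathsf P_v(t)=\chi(P_v,\widehat{\mathcal O}^{\rm vir})$ and $[k]_t=(t^{k/2}-t^{-k/2})/(t^{1/2}-t^{-1/2})$. Following [T1], define $\mathsf{VW}$ by
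$$1+\sum_v\mathsf P_v(t)x^v=\exp\Big(\sum_v(-1)^{\chi(v)-1}[\chi(v)]_t\,\mathsf{VW}(v)\,x^v\Big).\tag{1}$$
The sums run over the positive multiples of a primitive vector. Throughout, we truncate such series at a fixed multiple, for which $H$ is generic and $n$ is large.

### Results

Define $a_\ell(t)$ by
$$\sum_\ell a_\ell(t)q^{\ell/2}=q^{-1/2}\prod_{m\ge1}\frac1{(1-tq^m)(1-q^m)^{10}(1-t^{-1}q^m)} .$$
Thus $a_{2k-1}(t)=t^{-k}\chi_{-t}(Y^{[k]})$ for $k\geq0$, and all other $a_\ell$ vanish.

**Theorem A.** *For either Brauer class, every $v\in\Lambda$ of positive rank and every generic $H$,*
$$\mathsf{VW}(v)=2\sum_{j\mid v,\ j\ \mathrm{odd}}\frac{a_{v^2/j^2}(t^j)}{j\,[j]_t}.$$

At $t=1$ this recovers the formula of [O1] when $d=1$, and the main theorem of [vBW] when $d=r=2$.

By [O2, Theorem 4.4], the untwisted invariants are independent of $H$ and depend only on the square, divisibility and type of $v$. Each such triple occurs in positive rank. So Theorem A proves Oberdieck's conjecture for all effective classes. By [O2, Theorem 1.3], that conjecture is equivalent to the following formula.

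**Corollary (refined Klemm–Mariño formula).** *The K-theoretic stable pair invariants of $\mathrm{Tot}(\omega)$ satisfy*
$$\sum_{\beta,k}\mathsf{PT}_{k,\beta}(-p)^kQ^\beta=\exp\Big(\sum_{j\ \rm odd}\frac2j\sum_{\beta>0}\Omega_{\beta^2/2}(p^j,t^j)Q^{j\beta}\Big),$$
*where, taking products over all choices of signs,*
$$\sum_k\Omega_kq^k=\prod_{m\ge1}\frac1{(1-q^m)^{8}}\prod_{m\ \rm odd}\frac1{(1-q^m)^2(1-t^{\pm1}q^m)(1-t^{\pm1/2}p^{\pm1}q^m)}.$$

A twisted sheaf of rank $r$ has an 't Hooft flux $c\in H^2(Y,\mathbb Z/r)$, the obstruction class of its projectivization. The flux is determined by $\mathcal A$ and the determinant $D$, defined for $d=2$ as in [vBW].

Fix $(\mathcal A,D)$ with flux $c$. For $r=2$, define $\mathsf{VW}(v,D)$ by recording determinants in (1). For odd $r$, the determinants $D$ and $D\otimes\omega$ give the same flux, and we take the average $\mathsf{VW}(v,D)=\frac12\mathsf{VW}(v)$. With $q=e^{2\pi i\tau}$, $t=e^{2\pi iz}$ and the usual sign $(-1)^{\rm vd}$, put
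$$Z_c(\tau,z)=\frac1{t^{1/2}-t^{-1/2}}\sum_{v=(r,c_1(D),*)}(-1)^{v^2+1}\,\mathsf{VW}(v,D)\,q^{v^2/2r}.$$

**Theorem B (S-duality).** *If $r=2$ or $r$ is odd, and in particular for every prime $r$,*
$$Z_c\Big(-\frac1\tau,\frac z\tau\Big)=\frac{(-1)^r\,\tau^{-5}e^{-\pi irz^2/\tau}}{|H^2(Y,\mathbb Z/r)|^{1/2}}\sum_{c'\in H^2(Y,\mathbb Z/r)}e^{2\pi i\,c\cdot c'/r}Z_{c'}(\tau,z).$$

For even $r\ge4$ we do not determine how $\mathsf{VW}(v)$ splits between the two determinants, so we do not claim S-duality in those ranks.

### Method

In §2 we express the Enriques invariant at $t^2$ as the trace of $\iota$ on the *non-reduced* K3 invariant at $t$. This refines the use of the Lefschetz formula in [vBW] and [O1, Appendix C]. In §§3–4 we convert that trace into a trace on BPS cohomology.

In §5 we compute the latter trace. For this we extend to positive rank the recent theorem of Davison–Hennecart–Kinjo–Schiffmann–Vasserot [DHKSV] on one-dimensional sheaves. They anticipated such an extension. Theorems A and B are proved in §§6–7.

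## 2. Reduction to the K3 cover

### Choice of surface

The invariants $\mathsf P_v(t)$ are unchanged by deformations of $(Y,\mathcal A,H)$. The eigenlattices of $\iota$ on $H^2(X,\mathbb Z)$ are $H^+=\pi^*\mathrm{Num}(Y)$ and $H^-\cong U\oplus U(2)\oplus E_8(-2)$.

If $d=1$, we deform so that $\mathrm{NS}(X)=H^+$, and we put $L=0$ and $\mathcal G=\mathcal O_X$.

Suppose $d=2$. By Beauville [Be], $\pi^*\mathcal A=\mathcal End(\mathcal G)$ for some bundle $\mathcal G$ as soon as $\mathrm{NS}(X)$ contains a class $L\in H^-$ with $L^2\equiv2 \bmod 4$. This congruence depends only on $L$ modulo $2$. Hence the hyperplanes $L^\perp$, for primitive such $L$ of square below any given bound, are dense in the period domain.

We may therefore assume $\mathrm{NS}(X)\cap H^-=\mathbb ZL$ with $L^2\ll0$. Then $\iota^*\mathcal G\cong\mathcal G(aL)$ for some $a$. The integer $a$ is odd, since otherwise a twist of $\mathcal G$ would descend and split $\mathcal A$. After twisting $\mathcal G$, we have $a=1$.

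In both cases the $\pi^*\mathcal A$-modules are the sheaves $\mathcal G\otimes F$, and $\iota$ acts by $F\mapsto\iota^*F(L)$. On the Mukai lattice it acts by $\sigma=e^{L/2}\iota^*e^{-L/2}$. A class $v$ corresponds to
$$w(v)=\pi^*v\cdot e^{-c_1(\mathcal G)/d},\qquad w(v)^2=2v^2.$$

**Lemma 2.1.** *(a) If $d=2$, then $w(\Lambda)$ is the $\sigma$-invariant lattice. If $d=1$, it has index two in that lattice, and $w^2/2$ is even for every invariant $w\notin w(\Lambda)$.*

*(b) The polarization $\pi^*H$ is $w(v)$-generic: it is orthogonal to no $\zeta\in\mathrm{NS}(X)$ with $-r^2w(v)^2/4-r^4/2\le \zeta^2<0$.*

*Proof.* (a) For $d=1$, the invariant classes are $\pi^*(\rho,\beta,m/2)$ with $m$ arbitrary, and the claim follows.

For $d=2$, a class $w=(r,c,s)$ is invariant exactly when $c-\iota^*c=rL$. Since $L^2\equiv2\bmod4$, some class of $H^-$ pairs oddly with $L$. Pairing with it shows that $r=2\rho$ is even. Then $c=\rho L+\pi^*\beta$, and
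$$we^{-L/2}=\pi^*(2\rho,\beta,m/4),\qquad m=2s-\rho L^2/2.$$
These vectors $(2\rho,\beta,m/4)$ form exactly $\Lambda$. Finally, $c_1(\mathcal G)=-L+\pi^*b$ for some $b$, and $e^{b/2}$ preserves $\Lambda$.

(b) Suppose $\zeta$ is such a class, and write $\zeta+\iota^*\zeta=\pi^*\xi$. By the Hodge index theorem, $0\ge\xi^2\ge2\zeta^2$. So $\xi=0$ by genericity of $H$. Thus $\zeta\in\mathbb ZL$, which is impossible. ∎

The set of Mukai vectors of topological $\mathcal A$-modules is constant in families. So the calculation in (a) also shows that $v\in\Lambda$ on every $Y$.

By (b), $\mathcal G\otimes F$ is semistable exactly when $F$ is, and then all stable factors of $F$ have proportional Mukai vectors.

### The Lefschetz formula

For an invariant class $w$, let $P^X_w$ be the space of pairs on $(X,\pi^*\mathcal A)$. Define $\mathcal V_X$ and $\widehat{\mathcal O}^{\rm vir}$ by the same formulas as on $Y$. The group $T\times\Gamma$ acts. Note that $\iota$ acts by $-1$ on the line $\mathbb A^1=H^0(\omega_X)$ of scalar Higgs fields.

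**Proposition 2.2.** *If $w=w(v)$, then*
$$\operatorname{tr}_\iota\chi(P^X_{w},\widehat{\mathcal O}^{\rm vir})=(-1)^{v^2+\chi(v)}\,\mathsf P_v(t^2).$$
*If $w\notin w(\Lambda)$, the trace is zero.*

*Proof.* Stable pairs have no automorphisms, so $\iota$-invariant families descend uniquely to $Y$. Stability is preserved in both directions, because the Harder–Narasimhan filtration and the subobject generated by $e$ are canonical. Hence $(P^X_w)^{T\times\Gamma}=P_v^T=:F$. This locus is empty if $w\notin w(\Lambda)$.

We use virtual localization [Qu] and Riemann–Roch. Localization applies to the diagonalizable group $T\times\Gamma$ by Thomason's concentration theorem [Th]. Let $y=t^ae^{x}$ run over the equivariant Chern roots of $\mathcal V|_F$, counted with signs. Then
$$\mathsf P_v(t)=\int_{[F]^{\rm vir}}\frac{\prod_{a=0}x}{\prod_{a=1}(-x)}\prod_yf_t(y),\qquad f_t(y)=t^{-1/2}\,\frac{t-y}{y-1}.\tag2$$

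On $F$ we have $\mathcal V_X=\mathcal V+\mathcal V'$, where $\iota$ acts trivially on $\mathcal V$ and by $-1$ on
$$\mathcal V'=R\Gamma(E(n)\otimes\omega)-R\mathrm{Hom}_{\mathcal A}(E,E\otimes\omega).$$
So the fixed obstruction theories agree. Since $\omega$ is torsion, Grothendieck–Riemann–Roch gives $\mathrm{ch}^T\mathcal V'=\mathrm{ch}^T\mathcal V$. The trace is therefore (2) with $f_t(y)$ replaced by
$$f_t(y)f_t(-y)=-f_{t^2}(y^2).$$
Now substitute $x\mapsto x/2$. On a component of virtual dimension $\delta$, this multiplies the integral by $2^{-\delta}$. It also multiplies the prefactor in (2) by $2^{-\delta}$. These factors cancel, and $\operatorname{rk}\mathcal V=v^2+\chi(v)$ gives the sign. ∎

## 3. The Donaldson–Thomas Hodge module

Let $w_0$ be the primitive vector on the ray of $w$, and put $w_k=kw_0$. We use the following notation.

- $\mathfrak M_k$ is the derived stack of semistable sheaves of class $w_k$, and $M_k$ is its projective good moduli space.
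- $\mathfrak N_k=T^*[-1]\mathfrak M_k$ is the stack of semistable Higgs sheaves.
- $P_k=P^X_{w_k}$. It is open in the vector bundle $H^0(E(n))$ over $\mathfrak N_k$, whose rank is $N_k=kN_1$.
- $h:\mathfrak N_k\to B_k=\mathrm{Sym}^{\operatorname{rk}w_k}\mathbb A^1$ records the eigenvalues of $\theta$. The induced map $h:P_k\to B_k$ is projective.
- $\Delta:\mathbb A^1\to B_k$ is the small diagonal, and $\mathbb L=H^*_c(\mathbb A^1)$.

Addition of cycles defines products and symmetric powers of Hodge modules on $\bigsqcup B_k$.

With its canonical orientation, $\mathfrak N_k$ carries a monodromic mixed Hodge module $\varphi_k$, constructed by Joyce and his collaborators; see [BDIKP, §6]. We use four known facts.

**(D1) Local form** [K]. Suppose a smooth cover of $\mathfrak M_k$ is the derived zero locus of a section $s$ of a vector bundle $V$ on a smooth variety. Let $f=\langle s,\cdot\rangle$ on $\mathrm{Tot}(V^\vee)$. Then $\varphi_k$ pulls back to $\varphi_f\mathbb Q\otimes\mathbb L^{-\operatorname{rk}V-w_k^2/2}$ on $\mathrm{Crit}(f)$. Vanishing cycles are normalized so that $\varphi_f\mathbb Q=\mathbb Q$ when $f=0$.

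**(D2) Dimensional reduction** [K, KK, BDIKP]. There is an isomorphism $H_c^*(\mathfrak N_k,\varphi_k)\cong H_c^*(\mathfrak M_k)\otimes\mathbb L^{-w_k^2/2}$.

**(D3) Integral identity** [KPS, De]. For the stack of extensions, with its maps $\mathrm{gr}$ to $\mathfrak N_j\times\mathfrak N_{k-j}$ and $\mathrm{ev}$ to $\mathfrak N_k$, one has $\mathrm{gr}_!\mathrm{ev}^*\varphi_k\cong\varphi_j\boxtimes\varphi_{k-j}$.

**(D4) Integrality and the support lemma** [BDIKP]. There are finite-dimensional graded mixed Hodge structures $\mathfrak b_k$, the BPS cohomology, such that
$$\bigoplus_{k\ge0}h_!\varphi_k\cong\mathrm{Sym}\Big(\bigoplus_{k\ge1}\mathfrak b_k\otimes\Delta_*\mathbb Q_{\mathbb A^1}\otimes H_c^*(B\mathbb G_m)\Big).$$
By (D2), the monodromy on $\mathfrak b_k$ is trivial.

These isomorphisms are natural for automorphisms of the category of sheaves. In (D4) this requires an invariant determinant line bundle, and we take $\det H^0(E(n))$. All four therefore commute with $\iota$. We take classes in the Grothendieck ring of $\Gamma$-equivariant monodromic mixed Hodge modules, completed as weights tend to $-\infty$.

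Let $\varphi_{P_k}$ be the unshifted pullback of $\varphi_k$ to $P_k$.

**Proposition 3.1.** *In this ring,*
$$\sum_{k\ge0}[h_*\varphi_{P_k}]x^k=\mathrm{Sym}\Big(\sum_{k\ge1}[\mathfrak b_k\otimes H^*(\mathbb P^{N_k-1})\otimes\Delta_*\mathbb Q_{\mathbb A^1}]\,x^k\Big).$$

*Proof.* This is the usual wall-crossing argument for framings. Stratify the vector bundle $H^0(E(n))$ over $\mathfrak N_k$ by the class $w_j$ of the semistable Higgs subobject generated by the section. The $j$-th stratum parametrizes extensions of an object of $\mathfrak N_{k-j}$ by a stable pair in $P_j$. Base change and (D3) give
$$\mathbb L^{N_k}[h_!\varphi_k]=\sum_j[h_*\varphi_{P_j}]\cdot[h_!\varphi_{k-j}].$$
Now use (D4) and $(\mathbb L^N-1)[H_c^*(B\mathbb G_m)]=[H^*(\mathbb P^{N-1})]$. ∎

## 4. Comparing K-theory with Hodge theory

Let $\widetilde T$ be a sufficiently divisible finite cover of $T$. Call a pure Hodge module *equivariant* if its filtered $\mathcal D$-module has a $\widetilde T$-action whose derivative is the action of the generating vector field. Such an action is unique if it exists. It passes to subquotients and projective direct images, and it descends along equivariant affine bundles.

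Let $\mathcal N$ be a $\Gamma$-equivariant monodromic Hodge module whose weight-graded pieces are equivariant. Index its monodromy eigenspaces by $0\le\alpha<1$, and define
$$\mathrm{DR}_t(\mathcal N)=\sum_{\alpha,p}t^{p-\alpha}\,[\mathrm{gr}^F_{-p}\mathrm{DR}(\mathrm{gr}^W\mathcal N_\alpha)]\in G_0^{\widetilde T\times\Gamma}.$$
For smooth $Z$ we have $\mathrm{DR}_t(\mathbb Q_Z)=\Lambda_{-t}\Omega_Z:=\sum(-t)^i\Omega^i_Z$, and $\mathrm{DR}_t(\mathbb L)=t$.

By Saito's strictness theorem [Sa], $\mathrm{DR}_t$ is additive and commutes with projective direct images. Pullback along a smooth map multiplies it by $\Lambda_{-t}$ of the relative cotangent bundle.

**Theorem 4.1.** *The class $\mathrm{DR}_t(\varphi_{P_k})$ is defined. After inverting nonzero polynomials in $t$,*
$$\mathrm{DR}_t(\varphi_{P_k})=(-t^{1/2})^{N_k}\,\widehat{\mathcal O}^{\rm vir}_{P_k}.$$

We first treat a global critical locus. The argument is a torus-equivariant version of the use of the $V$-filtration in [MSS2].

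**Lemma 4.2.** *Let $Z$ be a smooth $T\times\Gamma$-variety. Let $f$ be a $\Gamma$-invariant function with $f(tz)=tf(z)$. Then $\mathrm{gr}^W\varphi_f\mathbb Q_Z$ is equivariant, and*
$$\mathrm{DR}_t(\varphi_f\mathbb Q_Z)=\big[\mathcal O\xrightarrow{df}t\,\Omega^1\xrightarrow{df}t^2\Omega^2\to\cdots\big]\quad\text{in }G_0^{\widetilde T\times\Gamma}(\mathrm{Crit}f).$$

*Proof.* Write $\mathcal K$ for the complex on the right. Let $u$ be the coordinate on the target of $f$, and $\partial=\partial_u$. Consider the graph module
$$\mathcal B=\bigoplus_{j\ge0}\mathcal O_Z\,\partial^j\delta,\qquad F_p\mathcal B=\bigoplus_{j\le p}\mathcal O_Z\,\partial^j\delta.$$
Here $u\delta=f\delta$, and a vector field $\eta$ acts by $\eta\delta=-\eta(f)\partial\delta$. Let $T\times\Gamma$ fix $\delta$, and give $\partial$ the character $t$. Form de Rham complexes in the $Z$ direction, with $\Omega^i$ in degree $i$. For $p\ge0$,
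$$\mathrm{gr}^F_p\mathrm{DR}(\mathcal B)\cong t^p\mathcal K.\tag3$$

The $V$-filtration on $\mathcal B$ is unique, hence $T\times\Gamma$-stable. By [Sa, §3.2] it has the following properties.

- The operator $\partial u-\alpha$ is nilpotent on $\mathrm{gr}_V^\alpha\mathcal B$, and $F$ is a good filtration on this $\mathcal D_Z$-module.
- The map $u:V^1\mathcal B\to V^2\mathcal B$ is a filtered isomorphism.
- For $\alpha<1$, the map $\partial:F_p\mathrm{gr}_V^\alpha\to F_{p+1}\mathrm{gr}_V^{\alpha-1}$ is an isomorphism.

The vanishing cycle module is $\bigoplus_{0\le\alpha<1}\mathrm{gr}^\alpha_V\mathcal B$.

Let $\xi$ be the generating vector field, so $\xi f=f$. The infinitesimal action of $T$ sends $g\partial^j\delta$ to $(\xi g-jg)\partial^j\delta$. Direct calculation shows that this operator is $\xi+\partial u$. On $\mathrm{gr}^W\mathrm{gr}_V^\alpha$ it is therefore $\xi+\alpha$. So this module is equivariant, and the action inherited from $\mathcal B$ is the canonical one twisted by $t^{-\alpha}$.

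Next we show that $C_p=\mathrm{gr}^F_p\mathrm{DR}(V^1\mathcal B)$ is acyclic for $p\gg0$. The filtration on $V^1/V^2$ is good, so $\mathrm{gr}^F_p\mathrm{DR}(V^1/V^2)$ is acyclic for $p\gg0$. Hence $u$ acts bijectively on the coherent cohomology sheaves of $C_p$. On $\mathrm{gr}^F\mathcal B$, the operator $u$ is multiplication by $f$. By Nakayama's lemma these sheaves vanish near $f=0$. Where $f\ne0$ we have $V^1\mathcal B=\mathcal B$ and $df\neq0$, so they vanish there by (3).

Filtering (3) by $V$ now gives, for $p\gg0$, a finite sum
$$t^p[\mathcal K]=\sum_{\alpha<1}[\mathrm{gr}^F_p\mathrm{DR}\,\mathrm{gr}_V^\alpha\mathcal B]=\sum_{0\le\alpha<1}\ \sum_{j\ge0}t^j\,[\mathrm{gr}^F_{p-j}\mathrm{DR}\,\mathrm{gr}_V^\alpha\mathcal B].$$
Dividing by $t^p$ proves the lemma. ∎

*Proof of Theorem 4.1.* Drop the index $k$. We present an affine bundle over $P$ as a global critical locus. All constructions are $\Gamma$-equivariant.

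*Step 1: an affine presentation.* Write $\mathfrak M=[Q/G]$, where $G=GL_N$ and $Q$ is the frame bundle of $H^0(E(n))$. The classical truncation of $Q$ is affine over $M$.

Embed $M\subset\mathbb P^m$ by a high power of a determinant line bundle. By Serre vanishing its sections extend to the derived stack, giving $\mathfrak M\to\mathbb P^m$.

Let $J\to\mathbb P^m$ be the Jouanolou torsor, that is, the affine variety of rank one idempotent matrices. Then $\widetilde Q=Q\times_{\mathbb P^m}J$ is a quasi-smooth affine derived scheme.

*Step 2: a global zero locus.* Embed $\widetilde Q$ equivariantly in a representation $U_0$ of $G\times\Gamma$. The conormal bundle is a summand of $R\otimes\mathcal O$ for some representation $R$. It therefore defines a map to the smooth affine variety $I$ of idempotents in $\mathrm{End}(R)$ of the appropriate rank.

Put $U=U_0\times I$. The conormal bundle of $\widetilde Q\subset U$ is the old one plus $\Omega_I$, so it extends to an equivariant bundle $V^\vee$ on $U$.

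Since $U$ is affine and the group is reductive, $V^\vee$ is equivariantly projective. Its map to the conormal bundle thus lifts to the fibre of $\mathcal O_U\to\mathcal O_{\widetilde Q}$. This gives an invariant section $s$ of $V$ and an étale closed immersion of $\widetilde Q$ into the derived zero locus of $s$. After shrinking $U$ to an invariant affine open set, this is an isomorphism.

*Step 3: the critical locus.* Consider $f=\langle s,\cdot\rangle$ on $\mathrm{Tot}(V^\vee)\times\mathbb C^N$. Modulo $G$, its critical locus parametrizes triples $(E,\theta,e)$ with a lift to $J$.

One-parameter subgroups with a limit correspond to $\mathbb Z$-filtrations of $(E,\theta)$ by semistable subobjects of the same reduced Hilbert polynomial, with $e$ in the part of weight $\ge0$. By the Hilbert–Mumford criterion, GIT stability for the determinant character is therefore stability of the pair.

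Let $Z$ be the quotient of the locus of stable points with trivial stabilizer in $\mathrm{Tot}(V^\vee)\times\mathbb C^N$. It is a smooth variety, and
$$\mathrm{Crit}(f|_Z)=\widetilde P:=P\times_{\mathbb P^m}J.$$

*Step 4: descent.* Let $\nu:\widetilde P\to P$ be the projection. On $\widetilde P$ we have $T_Z=\mathcal V+T_\nu+V+tV^\vee$ in K-theory. So the critical obstruction theory has class $\nu^*T^{\rm vir}+T_\nu-t\Omega_\nu$.

The formula of [T3] expresses a virtual structure sheaf in terms of the scheme and the class of its obstruction theory. It gives $\mathcal O^{\rm vir}_{\widetilde P}=\nu^*\mathcal O^{\rm vir}_P\cdot\Lambda_{-1/t}T_\nu$. Hence
$$[\mathcal K]=(-t)^{\dim Z}K_Z\otimes\mathcal O^{\rm vir}_{\widetilde P}=t^{\operatorname{rk}V}(-t^{1/2})^{w^2+N}\,\nu^*\widehat{\mathcal O}^{\rm vir}_P\cdot\Lambda_{-t}\Omega_\nu.$$
On the other hand, (D1) and Lemma 4.2 show that $\mathrm{gr}^W\varphi_P$ is equivariant and that
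$$[\mathcal K]=t^{\operatorname{rk}V+w^2/2}\,\nu^*\mathrm{DR}_t(\varphi_P)\cdot\Lambda_{-t}\Omega_\nu.$$

The class $\Lambda_{-t}\Omega_\nu$ comes from $\mathbb P^m$, on which $T$ acts trivially. It is a polynomial in $t$ with constant term $1$ over the finite-rank ring $K^\Gamma(\mathbb P^m)$. So it is invertible over $\mathbb Q(t)$. Finally, $\nu^*$ is an isomorphism on equivariant $G_0$, and $w^2$ is even. ∎

## 5. The trace on BPS cohomology

For a graded mixed Hodge structure $\mathfrak b$ with a $\Gamma$-action, put
$$\operatorname{tr}_{\iota,t}(\mathfrak b)=\sum_{i,p}(-1)^it^p\operatorname{tr}(\iota\mid\mathrm{gr}_F^p\mathfrak b^i).$$

**Theorem 5.1.** *For all $k\ge1$, we have $\operatorname{tr}_{\iota,t}(\mathfrak b_k)=a_{w_k^2/2}(t^2)$.*

### Results used

A *triple* $(S,w,H)$ consists of a projective K3 surface, an effective Mukai vector $w=kw_0$ with $w_0$ primitive and $w_0^2>0$, and a $w$-generic polarization. Let $\mathbf H=\bigoplus_{j\le k}H^{BM}_*(\mathfrak M_j)$ be its truncated cohomological Hall algebra.

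Let $\mathbb D=\mathrm{Sym}(\bigoplus_{i\ge1}\widetilde H_i)$, where $\widetilde H_i$ is a copy of the Mukai Hodge structure in degree and weight $2i$. The Künneth components of the Mukai vector of the universal sheaf map $\mathbb D$ to $H^*(\mathfrak M_j)$. Put
$$R_j=\mathbb D\cap[\mathfrak M_j]\subset H_*^{BM}(\mathfrak M_j).$$
This is a quotient $\mathbb D/I_j$ of graded Hodge structures.

**(K1)** [DHS]. The BPS Lie algebra inside $\mathbf H$ is freely generated by the spaces $IH^*(M_j)$. It satisfies a natural PBW isomorphism $\mathbf H\cong\mathrm{Sym}(\mathrm{BPS}\otimes H^*(B\mathbb G_m))$, where $H^*(B\mathbb G_m)$ acts through a tautological line bundle.

**(K2)** [DHKSV, Theorems 1.4–1.6]. For one-dimensional sheaves, $\bigoplus R_j$ is a Lie algebra with enveloping algebra $\mathbf H$. As a graded Hodge structure, the space $R$ for the class $(0,\gamma,\chi)$ is independent of $\chi$.

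**(K3)** [PR]. Two triples with the same $k$ and $w_0^2$ are connected by deformations of triples and by isomorphisms of moduli stacks. The isomorphisms come from changes of polarization, tensoring with line bundles, and the Fourier–Mukai transform with kernel the ideal of the diagonal, possibly followed by dualization. Along the deformations, the spaces $M_j$ form locally trivial families.

### Transport along the moves in (K3)

**Lemma 5.2.** *In a deformation of triples, the spaces $\mathbf H$ form a local system, compatibly with the product and the tautological classes.*

*Proof.* We may take the base to be a smooth curve. The groups $H_c^i(\mathfrak M_{j,s})$ are the stalks of constructible sheaves on it. The transposes of the product and of the tautological operators are defined in families. So for $s$ near a given point $0$ there is a specialization map $\mathrm{sp}:\mathbf H_s\to\mathbf H_0$ respecting both.

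By (K1) and local triviality, the two sides have the same graded dimension. By (K1) again, it suffices to show that the image contains each $IH^*(M_{j,0})$.

Let $p:\mathfrak M_j\to M_j$ be the good moduli map. Suppressing shifts, the inclusion $IH^*(M_j)\subset\mathbf H$ is dual to the canonical map $p_!\mathbb Q\to IC$. This map factors through the top perverse cohomology. With $\psi$ denoting nearby cycles, consider
$$p_{0!}\mathbb Q\longrightarrow\psi(p_!\mathbb Q)\longrightarrow\psi(IC)=IC_{M_{j,0}},$$
where the equality uses local triviality.

The composite agrees with the canonical map on the dense stable locus, where the family is smooth. Both maps factor through the top perverse cohomology. A map from a perverse sheaf to $IC$ is determined on a dense open set, so they agree everywhere. Dually, $\mathrm{sp}$ maps $IH^*(M_{j,s})$ onto $IH^*(M_{j,0})$. ∎

For a triple, put $\mathsf T=\langle H,c_1(w)\rangle^\perp\subset H^2(S,\mathbb C)$. For a nondegenerate subspace $W$ of the complex Mukai lattice, let $SO(W)$ act trivially on $W^\perp$. It then acts on $\mathbb D$.

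**Proposition 5.3.** *For every triple, the following hold.*

*(a) The symmetrized product $\mathrm{Sym}(\bigoplus R_j)\to\mathbf H$ is an isomorphism in classes up to $w$.*

*(b) The ideals $I_j$ are $SO(\mathsf T)$-stable.*

*(c) Let $W\subset\mathsf T$ be nondegenerate of dimension $12$, let $\gamma\in SO(W)$, and put $\ell=w_j^2/2+1$. Then*
$$(1-y)\sum_iy^{i-\ell}\operatorname{tr}(\gamma\mid R_j^{2i})=[q^\ell]\prod_{m\ge1}\frac{1}{(1-yq^m)(1-y^{-1}q^m)(1-q^m)^{10}\det_W(1-q^m\gamma)}.$$

*Proof.* Statement (a) holds for one-dimensional sheaves by (K2). The isomorphisms in (K3) preserve it, and deformations preserve it by Lemma 5.2.

For (b), Lemma 5.2 lets us assume that $(S,H,c_1)$ is very general in its deformation class. The Hodge group is then $SO(\mathsf T)$, and $I_j$ is a Hodge substructure.

For (c), all the subspaces $W$ are conjugate under $SO(\mathsf T)$. So by (b) it suffices to check one of them. Deformations preserve (c). For each isomorphism in (K3), choose $W$ orthogonal to the at most four divisor classes involved. The induced isometry is $\pm1$ on $W$, so (c) is again preserved.

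We may thus assume that $S$ is very general of Picard rank one and $w_0=(0,H,1)$. Then the $SO(\mathsf T)$-module $R_j$ is determined by its Hodge structure. By (K2) we may replace $w_j$ with the primitive vector $(0,jH,1)$. Applying (K3) to this vector, we may replace it with $(1,0,1-\ell)$.

In that case $R=H^*(S^{[\ell]})\otimes H^*(B\mathbb G_m)$ by Markman's theorem on tautological generation [Ma]. Statement (c) is then the Göttsche–Soergel formula for this Hodge structure [GS]. ∎

### Proof of Theorem 5.1

Suppose first that $w_0^2>0$. Write $H$ for $\pi^*H$, and write $w_0=(r,c,s)$.

We claim that $I_j$ is stable under $SO(e^{c/r}H^\perp)$, where $H^\perp\subset H^2(X,\mathbb C)$. Apply Proposition 5.3(b) to the tensor products of $w$ with line bundles $C$. This shows that $I_j$ is stable under each group $SO(e^{c/r}\langle H,c+rC\rangle^\perp)$.

Since $\operatorname{rk}\mathrm{NS}(X)\ge3$, we obtain two distinct nondegenerate hyperplanes of $e^{c/r}H^\perp$ in this way. Their groups generate $SO(e^{c/r}H^\perp)$, because $\mathfrak{so}_{20}$ is maximal in $\mathfrak{so}_{21}$. This proves the claim.

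By conjugation, (c) now applies to
$$W=e^{c/r}H^-_{\mathbb C}=e^{L/2}H^-_{\mathbb C}.$$
This is the $(-1)$-eigenspace of $\sigma$. The involution $\iota$ fixes the fundamental class, so it acts on $R_j$ as $-1\in SO(W)$.

The Hodge grading is given by the degree together with the element $\lambda(t)\in SO(W)$ that acts by $t$ on $H^{2,0}$, by $t^{-1}$ on $H^{0,2}$, and trivially on their orthogonal complement. Put $y=t$ and $\gamma=-\lambda(t)$ in (c). The product becomes
$$\prod_{m\ge1}\frac1{(1-t^2q^{2m})(1-q^{2m})^{10}(1-t^{-2}q^{2m})}.$$
Its $q^\ell$ coefficient is $a_{\ell-1}(t^2)$.

Comparing Proposition 5.3(a) with (D2) and (D4) gives the $\Gamma$-equivariant identity
$$[\mathfrak b_j]=(1-\mathbb L^{-1})\,\mathbb L^{\ell}\,[R_j^\vee].$$
Since $a_{\ell-1}(t)=a_{\ell-1}(t^{-1})$, this proves the theorem when $w_0^2>0$.

Suppose next that $w_0^2=0$. Then $M_1$ is a K3 surface with $H^2(M_1)=w_0^\perp/w_0$. The involution acts by $-1$ on a $12$-dimensional subspace containing $H^{2,0}$ and $H^{0,2}$, and trivially on its complement. So $\operatorname{tr}_{\iota,t}H^*(M_1)=0$.

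By [DHS], the BPS sheaf on $M_k=\mathrm{Sym}^kM_1$ is a shift of the constant sheaf on the small diagonal. Its $\Gamma$-structure is the natural one up to sign. Hence $\operatorname{tr}_{\iota,t}(\mathfrak b_k)=0=a_0$.

If $w_0^2=-2$, the classical stack is $BGL_k$. So $\mathfrak b_1=\mathbb Q$ with trivial action, and the other $\mathfrak b_k$ vanish. If $w_0^2<-2$, all the stacks are empty. Both cases agree with the formula. ∎

## 6. Proof of Theorem A

Apply $\chi(B_k,\mathrm{DR}_t(-))$ to Proposition 3.1.

Each term on the right is the symmetric-group invariant part of a finite direct image of a constant Hodge module on a power of $\mathbb A^1$. The graded de Rham functor respects these operations [MSS1]. So the right side becomes the character of the graded symmetric algebra on
$$\bigoplus_k\mathrm{gr}_F\big(\mathfrak b_k\otimes H^*(\mathbb P^{N_k-1})\big)\otimes\Omega^\bullet(\mathbb A^1)\,x^k.$$

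Let $\epsilon$ be the sign character of $\Gamma$. The coordinate on $\mathbb A^1$ has character $\epsilon t^{-1}$, so
$$\chi(\mathbb A^1,\Lambda_{-t}\Omega)=\frac{1-\epsilon}{1-\epsilon t^{-1}}.$$
At the element $\iota^j$, with $t$ replaced by $t^j$, this is $0$ for even $j$ and $2/(1+t^{-j})$ for odd $j$.

Now take the trace of $\iota$. Theorems 4.1 and 5.1 give
$$\sum_{k\geq0}(-t^{1/2})^{N_k}\operatorname{tr}_\iota\chi(P_k,\widehat{\mathcal O}^{\rm vir})\,x^k=\exp\Big(\sum_{j\ \rm odd}\sum_{k\ge1}\frac2j\,a_{w_k^2/2}(t^{2j})\,\frac{t^{jN_k}-1}{t^j-t^{-j}}\,x^{jk}\Big).$$

By Lemma 2.1(a) and Proposition 2.2, only classes $w_k=w(v)$ contribute on either side. For these, $N_k=2\chi(v)$. Hence
$$1+\sum_v(-1)^{v^2+\chi(v)}t^{\chi(v)}\mathsf P_v(t^2)x^v=\exp\Big(\sum_{j\ \rm odd}\sum_v\frac2j\,a_{v^2}(t^{2j})\,t^{j\chi(v)}[\chi(v)]_{t^{2j}}\,x^{jv}\Big).$$

The factor $(-1)^{v^2+\chi(v)}t^{\chi(v)}$ is multiplicative in $v$, so we absorb it into $x^v$. We then rename $t^2$ as $t$. Only odd $v^2$ occurs on the right, and $[\chi]_{t^j}=[j\chi]_t/[j]_t$. Therefore
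$$1+\sum_v\mathsf P_v(t)x^v=\exp\Big(\sum_{j\ \rm odd}\sum_v(-1)^{\chi(jv)-1}[\chi(jv)]_t\,\frac{2a_{v^2}(t^j)}{j[j]_t}\,x^{jv}\Big).$$
Comparison with (1) proves Theorem A. ∎

## 7. Proof of Theorem B

Put
$$g(\tau,z)=\frac{\sum_\ell a_\ell(t)q^{\ell/2}}{t^{1/2}-t^{-1/2}}=\frac1{\eta(\tau)^9\vartheta(\tau,z)},$$
where $\vartheta$ is the odd Jacobi theta function. It has weight $-5$ and index $-\frac12$ for $SL_2(\mathbb Z)$. Its multiplier $\varepsilon$ is the sign character of $SL_2(\mathbb F_2)\cong S_3$.

Write $(f|S)(\tau,z)=\tau^5e^{\pi irz^2/\tau}f(-1/\tau,z/\tau)$. Let $\mathcal F$ be the unitary Fourier transform on $H^2(Y,\mathbb Z/r)$. We must show that $Z|S=(-1)^r\mathcal FZ$.

### Odd rank

Here $H^2(Y,\mathbb Z/r)=\mathrm{Num}(Y)/r$, and all fluxes are untwisted. Theorem A gives
$$Z_c=\frac1r\sum_{\substack{jk=r\\ j\mid c}}\ \sum_{b\bmod k}e^{-2\pi ib(c/j)^2/k}\,g\Big(\frac{j\tau+2b}k,jz\Big).$$
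We recognize this as a Hecke transform, as in [MNVW].

Fix a splitting $\beta=\beta_++\beta_-$ of $\mathrm{Num}(Y)_{\mathbb R}$ into positive and negative parts. Put
$$\Theta_c(\tau,\xi)=\sum_{\beta\equiv c\bmod r}q^{-\beta_-^2/2r}\,\bar q^{\,\beta_+^2/2r}\,e^{2\pi i\beta\cdot\xi},$$
and let $\Theta$ be this series for $r=1$. Then
$$\sum_cZ_c\Theta_c=\frac1r\sum_{jk=r}\ \sum_{b\bmod k}(g\Theta)\Big(\frac{j\tau+2b}k,jz,j\xi\Big).\tag4$$

The lattice is even and unimodular, so $g\Theta$ has weight $(-\frac12,\frac12)$ and multiplier $\varepsilon$. The matrices $\left(\begin{smallmatrix}j&2b\\0&k\end{smallmatrix}\right)$ represent the $SL_2(\mathbb Z)$-cosets of determinant $r$, and all are congruent to the identity modulo $2$. Hence (4) has the same weight and multiplier, with the indices multiplied by $r$.

By Poisson summation, the vector $(\Theta_c)$ transforms under $\tau\mapsto-1/\tau$ by the finite Fourier transform, with weight $(\frac92,\frac12)$. The $\Theta_c$ are linearly independent functions of $\xi$, and $Z_c=Z_{-c}$. Since $\varepsilon(S)=-1$, we obtain $Z|S=-\mathcal FZ$.

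### Rank two: separating the determinants

**Proposition 7.1.** *Let $d=1$ and $r=2$. If $v\notin2\Lambda$, then $\mathsf{VW}(v,D)=0$. If $v=2v'$ and $C$ is a line bundle with class $c_1(v')$, then*
$$\mathsf{VW}(v,C^2)=-\mathsf{VW}(v,C^2\otimes\omega)=\frac{a_{v'^2}(t^2)}{[2]_t}.$$

*Proof.* The two determinants have total invariant zero by Theorem A. We compute the difference of their pair invariants.

*Fixed pairs with $\theta=0$.* Put $V=-R\mathrm{Hom}(E,E)$ and $W=H^0(E(n))$, where $W$ has rank $\chi$. These pairs form a projective scheme $P^0(D)$ of virtual dimension $v^2+\chi$. Up to a factor independent of $D$, they contribute
$$I(D)=\int_{[P^0(D)]^{\rm vir}}\mathsf X(V+W).$$
Here $\mathsf X$ is the multiplicative class of $x(1-te^{-(1-t)x})/(1-e^{-(1-t)x})$.

Since $c_1(Y)$ is torsion, Grothendieck–Riemann–Roch shows that $\mathrm{ch}_i(V)=0$ for odd $i$. So $\mathsf X(V)$ has terms only in even complex degree.

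We now use a master space in the manner of Mochizuki [Mo]. Consider the projective moduli space of semistable $E$ of determinant $D$ with two sections $e_1,e_2$ that together generate $E$ in the semistable category. Let $\mathbb C^*$ scale $e_2$, with equivariant parameter $u$. The virtual tangent class is $V+W_1+W_2$.

The equivariant integral of $\mathsf X(V+W_1)c_{\chi-1}(W_2)$ has no $u^{-1}$ term. The fixed loci contribute to that term as follows.

- The locus $e_2=0$ contributes $\chi\cdot I(D)$.
- On the locus $e_1=0$, the residue of $\mathsf X(W_1)/c_\chi(W_1)$ is the constant $-(1+t+\dots+t^{\chi-1})$. The contribution is thus a multiple of $\int\mathsf X(V)c_{\chi-1}(W)$. This vanishes because $v^2+1$ is odd.
- The remaining loci consist of sums $(I_{Z_1}\otimes C_1,e_1)\oplus(I_{Z_2}\otimes C_2,e_2)$. By genericity they occur only if $v=2v'$, with both summands of class $v'$. Each determinant arises from two ordered pairs $(C_1,C_2)$. By Grothendieck–Riemann–Roch, the contribution depends only on the rational classes of the $C_i$.

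It follows that $I(D)=I(D\otimes\omega)$.

*Fixed pairs with $\theta\ne0$.* Here $E=E_0\oplus t^{-1}E_1$ and $e\in H^0(E_0(n))$. The map $\theta:E_0\to E_1\otimes\omega$ is a nonzero map of stable sheaves with the same Hilbert polynomial, hence an isomorphism. So $v=2v'$ and $D=C^2\otimes\omega$.

This fixed locus $F$ is a $\mathbb P^{\chi(v')-1}$-bundle over two copies of a Hilbert scheme. Write $V_0,W_0$ for the classes $V,W$ of $E_0$. Numerically we have
$$T_F=V_0+W_0,\qquad V_0=V_0^\vee,\qquad \mathcal V=(1+t^{-1})W_0+(2+t+t^{-1})V_0.$$
Therefore
$$T^{\rm vir}=(T_F-t^2T_F^\vee)+(t^{-1}T_F-tT_F^\vee).$$
In (2), the second bracket contributes $(-1)^{\dim F}$. The first contributes $(-t)^{-\dim F}\chi_{-t^2}(F)$. The total is $2[\chi(v')]_{t^2}\,a_{v'^2}(t^2)$.

The quadratic terms in (1) are the same for both determinants. If $v\notin2\Lambda$, the two invariants are thus equal. If $v=2v'$, then
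$$[2\chi(v')]_t\big(\mathsf{VW}(v,C^2)-\mathsf{VW}(v,C^2\otimes\omega)\big)=2[\chi(v')]_{t^2}\,a_{v'^2}(t^2).$$
Together with the vanishing of the sum, this proves the proposition. ∎

### Rank two: the transformation

The group $H^2(Y,\mathbb Z/2)$ has order $2^{12}$. Let $K$ be the class of $\omega$, and let $\mathcal P$ be the Pontryagin square, with values in $\mathbb Z/4$.

A flux $c$ belongs to the nontrivial Brauer class exactly when $c\cdot K=1$. Let $\mathbf 1_{\rm tw}$ be the indicator function of these fluxes. For them, $\mathcal P(c)$ is odd and $\mathcal P(c+K)=\mathcal P(c)+2$.

The congruence $p_1\equiv\mathcal P(w_2)\bmod 4$ for $SO(3)$-bundles gives $v^2\equiv-\mathcal P(c)\bmod4$. So for a twisted rank two class $v$, only one of the two determinants occurs. Also $v^2$ is odd, so twisted rank two moduli spaces of odd virtual dimension are empty. This answers a question of [vBW].

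Put
$$g_1=g(2\tau,2z),\qquad g_2=g(\tfrac\tau2,z),\qquad g_3=g(\tfrac{\tau+1}2,z).$$
Theorem A and Proposition 7.1 give, as a function of the flux,
$$Z=-(\delta_0-\delta_K)\,g_1+\mathbf 1_{\rm tw}\,g_2+\mathbf 1_{\rm tw}\,i^{\mathcal P}g_3.\tag5$$
The transformation law of $g$ yields
$$g_1|S=-2^5g_2,\qquad g_2|S=-2^{-5}g_1,\qquad g_3|S=-g_3.$$

In the Gauss sum $\sum_ci^{\mathcal P(c)}$, the twisted fluxes cancel in pairs $c,c+K$. The others give
$$2\sum_{\beta\in\mathrm{Num}(Y)/2}(-1)^{\beta^2/2}=2^6.$$
Completing the square gives $\mathcal F(i^{\mathcal P})=i^{-\mathcal P}$. Separating the parts that are even and odd under $c\mapsto c+K$, we find
$$\mathcal F(\mathbf 1_{\rm tw}i^{\mathcal P})=\mathbf 1_{\rm tw}i^{-\mathcal P}=-\mathbf 1_{\rm tw}i^{\mathcal P}.$$
Also $\mathcal F(\delta_0-\delta_K)=2^{-5}\mathbf 1_{\rm tw}$ and $\mathcal F\mathbf 1_{\rm tw}=2^5(\delta_0-\delta_K)$. Substituting these identities in (5) gives $Z|S=\mathcal FZ$. This completes the proof of Theorem B. ∎

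## References

- [BDIKP] C. Bu, B. Davison, A. Ibáñez Núñez, T. Kinjo, T. Pădurariu, *Cohomology of symmetric stacks*, arXiv:2502.04253.
- [Be] A. Beauville, *On the Brauer group of Enriques surfaces*, Math. Res. Lett. 16 (2009).
- [De] P. Descombes, *Hyperbolic localization in Donaldson–Thomas theory*, arXiv:2506.22400.
- [DHKSV] B. Davison, L. Hennecart, T. Kinjo, O. Schiffmann, E. Vasserot, *Hecke operators on symplectic surfaces and χ-independence*, arXiv:2607.01355.
- [DHS] B. Davison, L. Hennecart, S. Schlegel Mejia, *BPS algebras and generalised Kac–Moody algebras from 2-Calabi–Yau categories*, arXiv:2303.12592; see also arXiv:2212.07668.
- [GS] L. Göttsche, W. Soergel, *Perverse sheaves and the cohomology of Hilbert schemes of smooth algebraic surfaces*, Math. Ann. 296 (1993).
- [JK] Y. Jiang, M. Kool, *Twisted sheaves and $SU(r)/\mathbb Z_r$ Vafa–Witten theory*, Math. Ann. 382 (2022).
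- [K] T. Kinjo, *Dimensional reduction in cohomological Donaldson–Thomas theory*, Compos. Math. 158 (2022).
- [KK] T. Kinjo, N. Koseki, *Cohomological χ-independence for Higgs bundles and Gopakumar–Vafa invariants*, arXiv:2112.10053.
- [KPS] T. Kinjo, H. Park, P. Safronov, *Cohomological Hall algebras for 3-Calabi–Yau categories*, arXiv:2406.12838.
- [Li] H. Liu, *Semistable refined Vafa–Witten invariants*, preprint.
- [Ma] E. Markman, *Generators of the cohomology ring of moduli spaces of sheaves on symplectic surfaces*, J. Reine Angew. Math. 544 (2002).
- [MNVW] J. Minahan, D. Nemeschansky, C. Vafa, N. Warner, *E-strings and N=4 topological Yang–Mills theories*, Nucl. Phys. B 527 (1998).
- [Mo] T. Mochizuki, *Donaldson type invariants for algebraic surfaces*, Lecture Notes in Math. 1972.
- [MSS1] L. Maxim, M. Saito, J. Schürmann, *Symmetric products of mixed Hodge modules*, J. Math. Pures Appl. 96 (2011).
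- [MSS2] L. Maxim, M. Saito, J. Schürmann, *Spectral Hirzebruch–Milnor classes of singular hypersurfaces*, Math. Ann. 377 (2020).
- [O1] G. Oberdieck, *Curve counting on the Enriques surface and the Klemm–Mariño formula*, arXiv:2305.11115.
- [O2] G. Oberdieck, *Towards refined curve counting on the Enriques surface I: K-theoretic refinements*, arXiv:2407.21318.
- [PR] A. Perego, A. Rapagnetta, *Irreducible symplectic varieties from moduli spaces of sheaves on K3 and Abelian surfaces*, Algebr. Geom. 10 (2023).
- [Qu] F. Qu, *Virtual pullbacks in K-theory*, Ann. Inst. Fourier 68 (2018).
- [Sa] M. Saito, *Modules de Hodge polarisables*, Publ. RIMS 24 (1988).
- [T1] R. Thomas, *Equivariant K-theory and refined Vafa–Witten invariants*, Comm. Math. Phys. 378 (2020).
- [T2] R. Thomas, *Refined sheaf counting on local K3 surfaces*, preprint.
- [T3] R. Thomas, *A K-theoretic Fulton class*, in Facets of Algebraic Geometry II (2022).
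- [Th] R. Thomason, *Une formule de Lefschetz en K-théorie équivariante algébrique*, Duke Math. J. 68 (1992).
- [vBW] D. van Bree, W. Wang, *Euler characteristics of moduli of twisted sheaves on Enriques surfaces*, arXiv:2502.21073.
- [VW] C. Vafa, E. Witten, *A strong coupling test of S-duality*, Nucl. Phys. B 431 (1994).
- [W] E. Witten, *AdS/CFT correspondence and topological field theory*, JHEP 12 (1998).
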